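\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\fq}{\mathfrak{q}}
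\newcommand{\sH}{\mathsf{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sX}{\mathsf{X}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Regularization by noise for all drifts at once]{Regularization by rough transport noise\\ for all drifts at once}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study transport equations on $\T^d$, $d\geq2$, driven by incompressible Kraichnan noise of regularity $\alpha$, with an irregular drift that may depend on the whole path of the noise. For spatially smooth noise such drifts destroy regularization by noise, as Flandoli, Gubinelli and Priola observed. We show that for rough noise they do not.
First, for every $\alpha\in(0,1)$, we prove that \emph{anomalous regularization} holds in operator norm, that is, for almost every realization and all initial data simultaneously.
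Second, for $\alpha<1/2$, we find a single event of probability one on which the equation is \emph{well posed for every drift} in $L^\infty_tC^\gamma_x$, $\gamma>\alpha$, and for every subcritical divergence-free drift in $L^q_tL^p_x$. One choice of noise covers all H\"older exponents.
Finally, on the same event, none of these divergence-free drifts can prevent \emph{anomalous dissipation}, and the $2$D Euler equations generate a locally Lipschitz flow on $L^2$ vorticities, for every forcing.
The main tool is a consequence of Lieb's concavity theorem, which bounds the trace exponential of the time-integrated energy spectrum by a scalar Feynman--Kac functional.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the stochastic transport equation
\begin{equation}\label{eq:main}
\mathrm{d}\theta+b\cdot\nabla\theta\dd t+\circ\,\mathrm{d}W\cdot\nabla\theta=f\dd t,\qquad \theta|_{t=0}=\theta_0\in L^2_x,
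\end{equation}
on $[0,T]\times\T^d$, $d\geq2$, with a drift $b$ that is both irregular and random. We do not assume that $b$, $f$ or $\theta_0$ is adapted. Three cases guide the discussion:
\begin{itemize}
\item H\"older drifts, with no condition on the divergence, chosen after the entire path of $W$ has been revealed;
\item divergence-free drifts that are merely integrable, chosen in the same way;
\item drifts determined by the solution, as in the $2$D Euler, surface quasi-geostrophic (SQG) and incompressible porous media (IPM) equations.
\end{itemize}
The field $W$ is centred Gaussian, with $\EE[W_t(x)\otimes W_s(y)]=(t\wedge s)\sum_{k\in\Z^d}\hat C(k)e^{ik\cdot(x-y)}$. We write $P_k^\perp$ for the orthogonal projection onto $k^\perp$.

\begin{ass}\label{ass:noise}
The matrices $\hat C(k)$ are real and symmetric, with $\hat C(-k)=\hat C(k)$, $\hat C(k)k=0$, $\hat C(0)=0$ and $\sum_k\Tr\hat C(k)<\infty$. For some $\alpha\in(0,1)$ and $c_0>0$,
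\begin{equation}\label{eq:lower}
\hat C(k)\geq c_0|k|^{-d-2\alpha}P_k^\perp\qquad\forall k\neq0.
\end{equation}
\end{ass}

This assumption is in force throughout. Equality in \eqref{eq:lower} gives the Kraichnan model \cite{Kra68}. Since only a lower bound is required, the single spectrum
\begin{equation}\label{eq:lognoise}
\hat C(k)=|k|^{-d}\big(\log(1+|k|)\big)^{-4}P_k^\perp
\end{equation}
satisfies the assumption for every $\alpha\in(0,1)$.

Let us recall the problem. Flandoli, Gubinelli and Priola \cite{FGP10} proved that a Brownian motion $W$, constant in space, makes \eqref{eq:main} well posed for \emph{deterministic} H\"older drifts with suitably integrable divergence. In \cite[Section 6.2]{FGP10} they raised the question of \emph{random} drifts, and showed that their noise cannot answer it: the drift $b_t(x)=b^0(x-W_t)$ turns \eqref{eq:main} back into the deterministic equation with drift $b^0$. The question is raised again in \cite{BFGM19}. Every spatially smooth noise meets the same obstruction, because one can push $b^0$ forward by its flow. For such noises, regularization for time-dependent drifts can only hold outside a null set that depends on the drift.

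We show that a spatially rough noise removes this dependence. On one event of probability one we obtain:
\begin{itemize}
\item \emph{quenched regularization}: the solution operator of the noise gains derivatives in operator norm;
\item \emph{well-posedness for all drifts} in the classes described below;
\item \emph{anomalous dissipation for all drifts} in the divergence-free class.
\end{itemize}

Since $b$ may anticipate the noise, stochastic integrals are not available in \eqref{eq:main}. We therefore start from a regularized equation that has a classical meaning for each $\omega$. For $n\geq2$, let $W^n$ be the restriction of $W$ to the modes $|k|\leq n$, and replace the other modes by their eddy diffusivity:
\begin{equation}\label{eq:reg}
\mathrm{d}\theta^n+b\cdot\nabla\theta^n\dd t+\circ\,\mathrm{d}W^n\cdot\nabla\theta^n=(A_n:D^2\theta^n+f)\dd t,\qquad A_n:=\frac12\sum_{|k|>n}\hat C(k).
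\end{equation}
For the Kraichnan model, $A_n:D^2=\kappa_n\Delta$ with $\kappa_n\sim n^{-2\alpha}$. Composition with the flow of $W^n$ turns \eqref{eq:reg} into a uniformly parabolic PDE. Let $S^n_{t,s}$ be its solution operator when $b=f=0$. As $n\to\infty$, these operators converge to the Le Jan--Raimond solution operator $S_{t,s}$ of the driftless equation, see Section \ref{subsec:solutions}. We set $S^\infty:=S$ and regard \eqref{eq:main} as the case $n=\infty$ of \eqref{eq:reg}.

\subsection{Quenched anomalous regularization}
Let $\Lambda_N$ be the Fourier multiplier with symbol $|\xi|^{1-\alpha}\one_{|\xi|\leq N}$, and let $\|\cdot\|$ be the $L^2_x$ norm.

\begin{thm}[Quenched regularization]\label{thm:reg}
Let $\alpha\in(0,1)$. There are a constant $C=C(d,\alpha,c_0)$ and a random variable $K\geq0$ with $\EE e^{K/C}<\infty$ such that, almost surely,
\begin{equation}\label{eq:quenched}
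\int_s^t\Big(\|\Lambda_NS^n_{r,s}\theta\|^2+\|\Lambda_N(S^n_{t,r})^*\theta\|^2\Big)\dd r\leq(C\log N+K)\|\theta\|^2
\end{equation}
for all $\theta\in L^2_x$, $0\leq s\leq t\leq T$, $N\geq2$ and $2\leq n\leq\infty$.
\end{thm}

The known estimates \cite{GGM24,DGP25,Row25} control the expectation for a fixed datum. Here the datum may be the worst one for the given realization. For the Kraichnan model on $\R^d$, the mean for a fixed nonzero datum already grows like $\log N$, by \cite[Theorem 1.3]{DGP25}. So \eqref{eq:quenched} has the same order as the estimate in the mean.

The idea of the proof is as follows. The mean energy spectrum evolves as the law of a Markov chain on $\Z^d$. We show that the trace exponential of the \emph{operator} $\int S_{r,0}^*\Lambda_N^2S_{r,0}\dd r$ is controlled by an exponential functional of this chain. A Hardy inequality for the chain bounds that functional by a power of $N$, and taking logarithms gives \eqref{eq:quenched}.

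\subsection{Well-posedness for all drifts}
From now on in this introduction, $\alpha<1/2$.

\begin{ass}\label{ass:drift}
The drift belongs to one of the following normed spaces $\mathcal{D}$:
\begin{itemize}
\item[(H)] $L^q_TC^\gamma_x$, with $\alpha<\gamma<1$ and $\frac{2-2\alpha}{q}<1-2\alpha$;
\item[(D)] the divergence-free fields in $L^q_TL^p_x$, with $\frac{2-2\alpha}{q}+\frac dp<1-2\alpha$.
\end{itemize}
\end{ass}

Condition (D) is the whole subcritical range for the scaling of the Kraichnan noise. Let $X^\beta$ be the space of weakly continuous paths in $L^2_x$ that belong to $L^2_TH^\beta_x$, and set
\[
\|\theta\|_{X^\beta}:=\sup_t\|\theta_t\|+\|\theta\|_{L^2_TH^\beta_x},\qquad \cX:=\bigcap_{\beta<1-\alpha}X^\beta.
\]
We call $\theta^n\in\cX$ a \emph{mild solution} of \eqref{eq:reg} if, for all $t\in[0,T]$ and $\phi\in L^2_x$,
\begin{equation}\label{eq:mild}
\langle\theta^n_t,\phi\rangle=\langle\theta_0,(S^n_{t,0})^*\phi\rangle+\int_0^t\langle f_r-b_r\cdot\nabla\theta^n_r,(S^n_{t,r})^*\phi\rangle\dd r.
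\end{equation}
The integral converges by Theorem \ref{thm:reg}, see Section \ref{sec:wp}. For $n<\infty$, mild solutions are the usual variational solutions.

\begin{thm}[Well-posedness for all drifts]\label{thm:wp}
Let $\alpha<1/2$. There is an event $\Omega_0$ of probability one, depending only on $W$ and $T$, such that the following holds for every $\omega\in\Omega_0$ and every $\mathcal D$ as in Assumption \ref{ass:drift}.
\begin{enumerate}[(i)]
\item For all $b\in\mathcal D$, $\theta_0\in L^2_x$, $f\in L^1_TL^2_x$ and $2\leq n\leq\infty$, there is a unique mild solution $\theta^n$.
\item For $M>0$ and $\beta<1-\alpha$ there is $R=R(K(\omega),M,\beta,\mathcal D)$, independent of $n$, such that
\[
\|\theta^n-\tilde\theta^n\|_{X^\beta}\leq R\big(\|\theta_0-\tilde\theta_0\|+\|f-\tilde f\|_{L^1_TL^2_x}+\|b-\tilde b\|_{\mathcal D}\big)
\]
for any two sets of data with norms at most $M$.
\item As $n\to\infty$, $\theta^n\to\theta:=\theta^\infty$ in $L^2_TH^\beta_x$ for every $\beta<1-\alpha$, and weakly in $L^2_x$ uniformly in time.
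\end{enumerate}
Moreover, if $\theta_0$ is $\mathcal F_0$-measurable and $b,f$ are progressively measurable, then $\theta$ is the unique It\^o solution of \eqref{eq:main} with paths in $\cX$.
\end{thm}

\begin{rmk}
Take the spectrum \eqref{eq:lognoise} and intersect the events for $\alpha=1/3,1/4,\dots$ Then almost every realization regularizes, simultaneously, every drift in $L^q_TC^\gamma_x$ with $\gamma>0$ and $q>2$. It also regularizes every divergence-free drift that satisfies the condition $2/q+d/p<1$ of Krylov and R\"ockner \cite{KR05}.
\end{rmk}

\begin{rmk}
For finite $n$, part (ii) is an estimate for ordinary parabolic equations, uniform as the diffusivity vanishes. It does not depend on any notion of solution for \eqref{eq:main}. Together with (iii), it shows that the limit is unchanged if $b$ is replaced in \eqref{eq:reg} by any sequence $b^n\to b$ in $\mathcal D$.
\end{rmk}

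\begin{rmk}
Uniqueness is asserted in $\cX$, not among all bounded weak solutions. We do not treat critical drifts, nor $\alpha\geq1/2$, where bounded drifts are no longer subcritical.
\end{rmk}

\subsection{Anomalous dissipation}
One may view $b$ as a control that knows the future of the noise and tries to preserve the energy. No such control exists.

\begin{thm}[Dissipation for all drifts]\label{thm:diss}
Let $\alpha<1/2$, $\omega\in\Omega_0$, and let $\mathcal D$ be of type \textup{(D)}. For all $M,\tau>0$ there is $c=c(K(\omega),M,\tau,\mathcal D)>0$ with the following property. If $\|b\|_{\mathcal D}\leq M$, $f=0$ and $\theta_0\in L^2_x$ has mean zero, then
\[
\|\theta^n_t\|^2\leq(1-c)\|\theta^n_s\|^2\qquad\text{whenever }t-s\geq\tau\text{ and }2\leq n\leq\infty.
\]
\end{thm}

\subsection{Active scalars}
Now let $d=2$ and $b=\sR\theta$, under one of the following conditions.

\begin{ass}\label{ass:active}
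Either
\begin{itemize}
\item[(BS)] $\sR=-\nabla^\perp(-\Delta)^{-1}$ (Euler), $\alpha<1/2$ and $E:=L^2_x$; or
\item[(CZ)] $\sR$ is a Fourier multiplier, bounded on $L^p_x$ for $1<p<\infty$, that maps real functions to real divergence-free fields (SQG, IPM), $\alpha<1-1/\sqrt2$ and $E:=L^\infty_x$.
\end{itemize}
\end{ass}

\begin{thm}[Stochastic flow for active scalars]\label{thm:active}
Let Assumption \ref{ass:active} hold and let $\omega\in\Omega_0$. For every initial time $s$, datum $\theta_s\in E$ and forcing $f\in L^1_TE$, equation \eqref{eq:main} with $b=\sR\theta$ has a unique mild solution in $\cX\cap L^\infty_TE$. It is the limit of the solutions of \eqref{eq:reg} with $b=\sR\theta^n$, in the sense of Theorem \ref{thm:wp}(iii).

On bounded subsets of $E\times L^1_TE$, the map $(\theta_s,f)\mapsto\theta$ is Lipschitz from $L^2_x\times L^1_TL^2_x$ to $X^\beta$, for every $\beta<1-\alpha$. For each $f$, the maps $\Gamma_{t,s}:\theta_s\mapsto\theta_t$ satisfy $\Gamma_{t,s}=\Gamma_{t,r}\circ\Gamma_{r,s}$ for all $s\leq r\leq t$. If $f=0$, the conclusion of Theorem \ref{thm:diss} holds for mean-zero data, with $c$ uniform on bounded subsets of $E$.
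\end{thm}

In particular, a forcing chosen after seeing the noise cannot produce non-uniqueness in this class, in contrast with Vishik's examples for the deterministic Euler equations on $\R^2$ \cite{Vis18}.

\subsection{Related literature}

\subsubsection{Random drifts}
Davie's theorem \cite{Dav07} and the results of \cite{BFGM19} give uniqueness path by path, with a null set that depends on the drift. For additive noise, random drifts have been treated under extra structure: they are Malliavin differentiable in \cite{DR16}, and time-independent in the applications of \cite{CG16,Cat16}. No additive path can regularize all time-dependent drifts, see \cite[Section 3.1]{GG20}.

\subsubsection{Rough Kraichnan noise}
The driftless equation was solved by Le Jan and Raimond \cite{LR02}. Anomalous dissipation on the torus is due to Rowan \cite{Row24}. Anomalous regularization in the mean was developed in \cite{CM26,GGM24,DGP25,Row25}, and deterministic drifts were added in \cite{CLP25}.

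The closest result on random drifts is due to Galeati, Luongo and Pappalettera \cite[Section 5.1]{GLP26}. They obtain regularization in the mean on $\R^d$ for progressively measurable, divergence-free drifts. Two of their techniques also appear here: a subcritical drift is absorbed by the regularizing effect of the noise, whatever its relation to $\theta$, and the estimate is applied to nonlinear functions of the solution.

For active scalars, pathwise uniqueness among adapted solutions is proved in \cite{CM26,BG26,GLP26} on $\R^2$ and in \cite{LT26} on $\T^2$. Some of these papers allow parameters that we do not. In all of them the exceptional set depends on the datum and on the forcing.

\subsubsection{Operator norm bounds}
The use of Lieb's theorem \cite{Lie73} together with successive conditioning is Tropp's method for matrix concentration \cite{Tro12}. Black, Drogin and Hern\'andez \cite{BDH25} have used matrix concentration to bound propagators of random Schr\"odinger equations. The master equation for the energy spectrum and its Poincar\'e inequalities are studied in \cite{Gal20,LTZ24,Row25}.

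\subsection{Structure of the paper}
Section \ref{sec:prelim} constructs the operators $S^n$ and $S$. Section \ref{sec:criterion} contains the general criterion for operator norm bounds, and Section \ref{sec:reg} applies it to prove Theorem \ref{thm:reg}. Theorems \ref{thm:wp} and \ref{thm:active} are proved in Section \ref{sec:wp}, and Theorem \ref{thm:diss} in Section \ref{sec:diss}. Two technical lemmas are deferred to Appendix \ref{app}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
We identify $\T^d=(\R/2\pi\Z)^d$ with $[-\pi,\pi]^d$ and normalize its measure. We write $e_\xi(x)=e^{i\xi\cdot x}$, $\hat\theta(\xi)=\langle\theta,e_\xi\rangle$ and $\delta_h\theta=\theta(\cdot+h)-\theta$. The multiplier with symbol $g$ is $g(D)$, and $\Pi_N:=\one_{|D|\leq N}$. The space $H^\beta_x$ has weight $\langle\xi\rangle^\beta=(1+|\xi|^2)^{\beta/2}$. Data are real, and linear operators are extended to complex functions. Implicit constants may depend on $d$, $T$, the covariance and the exponents in use, but not on $n$, $N$ or $\omega$.

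\subsection{Structure of the noise}
For each pair $\pm k$, choose an orthonormal eigenbasis of $\hat C(k)$. To an eigenvector $v$ with eigenvalue $\lambda$, associate the fields $\sqrt{2\lambda}\,v\cos(k\cdot x)$ and $\sqrt{2\lambda}\,v\sin(k\cdot x)$. List these fields as $(\sigma_j)$, and let $J_n$ index those with $|k|\leq n$. Then
\[
W^n=\sum_{j\in J_n}\sigma_jW^j,\qquad \nabla\cdot\sigma_j=0,\qquad \sigma_j\cdot\nabla\sigma_j=0,\qquad \sum_j\|\sigma_j\|_{L^\infty_x}^2<\infty,
\]
where the $W^j$ are independent Brownian motions on $[0,\infty)$ for a filtration $(\mathcal F_t)$. Put
\[
A:=\frac12\sum_k\hat C(k),\qquad \fq(\xi,k):=\xi\cdot\hat C(k)\xi=\fq(\xi+k,-k).
\]
A direct computation gives
\begin{equation}\label{eq:qv}
\sum_{j\in J_n}|\langle\theta,\sigma_j\cdot\nabla e_\xi\rangle|^2=\sum_{|k|\leq n}\fq(\xi,k)|\hat\theta(\xi+k)|^2,\qquad \sum_k\fq(\xi,k)=2\,\xi\cdot A\xi.
\end{equation}
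By \eqref{eq:lower} and the symmetries of the lattice, $A_n\gtrsim n^{-2\alpha}I$ for $n<\infty$.

\subsection{Solution concepts and approximations}\label{subsec:solutions}
Consider \eqref{eq:reg} with $b=0$ and a forcing $F\in L^1_TL^2_x+L^2_TH^{-1}_x$. If $F$ is progressively measurable, an \emph{It\^o solution at level} $n\leq\infty$ is a progressively measurable process with paths in $L^2_TL^2_x$ such that, for all $\xi$,
\begin{equation}\label{eq:ito}
\mathrm{d}\hat\theta(\xi)=\big(\hat F(\xi)-(\xi\cdot A\xi)\hat\theta(\xi)\big)\dd t+\sum_{j\in J_n}\langle\theta,\sigma_j\cdot\nabla e_\xi\rangle\dd W^j.
\end{equation}
An It\^o solution of \eqref{eq:main} is one at level $\infty$ with $F=f-b\cdot\nabla\theta$. The next proof is the maximum principle argument of \cite{Gal20}.

\begin{lem}\label{lem:itouniq}
For given $n\leq\infty$, $F$ and initial datum, there is at most one It\^o solution.
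\end{lem}

\begin{proof}
Let $\rho$ be the difference of two solutions. Let $\tau\leq T$ be the first time at which $\int_0^t\|\rho\|^2$ reaches a given level, and set $u(\xi):=\EE\int_0^\tau|\hat\rho_t(\xi)|^2\dd t$. Then $u\in\ell^1$ and $u(0)=0$. For $\xi\neq0$, variation of constants, It\^o's isometry and \eqref{eq:qv} give
\[
u(\xi)\sum_k\fq(\xi,k)\leq\sum_k\fq(\xi,k)\,u(\xi+k).
\]
If $u$ had a positive maximum at $\xi$, we would get $u(\xi+k)=u(\xi)$ for every $k$ not parallel to $\xi$. This contradicts $u\in\ell^1$.
\end{proof}

For $n<\infty$ there is also a pathwise notion. By \cite[Chapter 4]{Kun90}, $W^n$ generates a flow $\Phi_t$ of smooth volume-preserving diffeomorphisms, whose spatial derivatives are jointly continuous. We say that $\theta$ is the \emph{variational solution} if $v_t:=\theta_t\circ\Phi_t$ belongs to $C_TL^2_x\cap L^2_TH^1_x$ and solves
\begin{equation}\label{eq:transformed}
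\partial_tv=\nabla\cdot(a\nabla v)+F\circ\Phi,\qquad a:=(D\Phi)^{-1}A_n(D\Phi)^{-T}.
\end{equation}
For almost every $\omega$ the matrix $a$ is bounded and uniformly elliptic, so the classical theory \cite{LM72} applies to all data. It gives contractions $S^n_{t,s}$ on $L^2_x$, weakly continuous in $(s,t)$, such that
\begin{equation}\label{eq:energy}
S^n_{t,s}=S^n_{t,r}S^n_{r,s},\qquad \|S^n_{t,s}\theta\|^2+2\int_s^t\|A_n^{1/2}\nabla S^n_{r,s}\theta\|^2\dd r=\|\theta\|^2.
\end{equation}
The solution with forcing is $S^n_{t,0}\theta_0+\cG^nF(t)$, where
\begin{equation}\label{eq:duhamel}
\langle\cG^nF(t),\phi\rangle:=\int_0^t\langle F_r,(S^n_{t,r})^*\phi\rangle\dd r.
\end{equation}
The operator $S^n_{t,s}$ depends only on the increments of $W^n$ in $[s,t]$, and its law depends only on $t-s$.

Finally, let $\widetilde W$ be a $d$-dimensional Brownian motion independent of $W$. Let $\Psi_{t,s}$ be the flow of $W^n+\sqrt{2A_n}\,\widetilde W$, and define the unitary operators $U^n_{t,s}\theta:=\theta\circ\Psi_{t,s}^{-1}$.

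\begin{lem}\label{lem:basic}
Let $2\leq n\leq m<\infty$.
\begin{enumerate}[(a)]
\item For adapted data, the variational solution is the It\^o solution at level $n$.
\item For fixed $s,t,\theta$, we have $S^n_{t,s}\theta=\EE[U^n_{t,s}\theta\mid W]=\EE[S^m_{t,s}\theta\mid W^n]$.
\item The families $\big((S^n_{T-s,T-t})^*\big)_{n,s,t}$ and $(S^n_{t,s})_{n,s,t}$ have the same law.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), apply It\^o's product rule to $\hat\theta_t(\xi)=\langle v_t,e_\xi\circ\Phi_t\rangle$. The first factor has finite variation, by \eqref{eq:transformed}.

For (b), note that $U^n_{t,s}\theta$ solves \eqref{eq:ito} with $F=0$ and an additional stochastic integral in $\widetilde W$. Conditioning on $W$ removes this integral. Likewise, conditioning the equation for $S^m_{t,s}\theta$ on $W^n$ removes the integrals with $j\notin J_n$. Lemma \ref{lem:itouniq} identifies both results with $S^n_{t,s}\theta$.

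For (c), the noise $\check W_t:=W_{T-t}-W_T$ has the law of $W$, and the flow of $\check W^n$ is $\Phi_{T-t}\circ\Phi_T^{-1}$. Since $a$ is symmetric, the adjoint of \eqref{eq:transformed} is the same equation run backwards. Hence the first family is the one constructed from $\check W$.
\end{proof}

By \eqref{eq:ito} and the Burkholder--Davis--Gundy inequality, for $p<\infty$ and $\|\theta\|\leq1$,
\begin{equation}\label{eq:holder}
\big\|\Pi_N(S^n_{t',s}-S^n_{t,s})\theta\big\|_{L^p_\omega L^2_x}\lesssim_p\min\big(1,\,N^2|t'-t|+N|t'-t|^{1/2}\big)\lesssim N|t'-t|^{1/2}.
\end{equation}
By Lemma \ref{lem:basic}(c), the same bound holds for the adjoints in the variable $s$.

\begin{lem}\label{lem:limit}
Almost surely there are contractions $S_{t,s}$, weakly continuous in $(s,t)$, such that $S^n_{t,s}\to S_{t,s}$ in the weak operator topology, uniformly in $(s,t)$. For fixed $s\leq r\leq t$, almost surely, $S_{t,s}=S_{t,r}S_{r,s}$.
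\end{lem}

\begin{proof}
Fix $\xi,\eta$ and put $m_n(s,t):=\langle S^n_{t,s}e_\xi,e_\eta\rangle$. By \eqref{eq:holder} and Kolmogorov's criterion, the $C^{1/3}$ norms of $m_n$ are bounded in $L^2_\omega$. By Lemma \ref{lem:basic}(b) these norms form a submartingale in $n$, so their supremum is almost surely finite. At rational $(s,t)$ the bounded martingale $m_n(s,t)$ converges. Hence $m_n$ converges uniformly, which proves the first claim.

For fixed times, $S^n_{t,s}e_\xi$ is a bounded martingale in a Hilbert space, so it converges strongly almost surely. We may therefore pass to the limit in the first identity of \eqref{eq:energy}.
\end{proof}

The bound \eqref{eq:holder} and Lemma \ref{lem:basic}(c) pass to $n=\infty$. The proof of Lemma \ref{lem:duhamel} below shows that $S_{t,0}\theta_0$ is the It\^o solution of the driftless equation, so $S$ is the operator of \cite{LR02}.

\section{A general criterion for operator norm bounds}\label{sec:criterion}

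In this section $(U_{t,s})_{s\leq t}$ is any family of random unitary operators on complex $L^2_x$ with the following properties:
\begin{itemize}
\item $U_{t,s}=U_{t,r}U_{r,s}$, and $t\mapsto U_t:=U_{t,0}$ is strongly continuous;
\item operators over non-overlapping intervals are independent, and $U_{t,s}$ has the law of $U_{t-s}$;
\item the law of $U_t$ is invariant under conjugation by translations.
\end{itemize}
Define
\[
p_t(\xi,\eta):=\EE|\langle U_te_\xi,e_\eta\rangle|^2,\qquad P_tg(\xi):=\sum_\eta p_t(\xi,\eta)g(\eta).
\]
The matrix $p_t$ is doubly stochastic. For bounded $g$, the operator $\EE[U_t^*g(D)U_t]$ commutes with translations, so
\begin{equation}\label{eq:closure}
\EE[U_t^*g(D)U_t]=(P_tg)(D).
\end{equation}
It follows that $(P_t)$ is a strongly continuous contraction semigroup on $\ell^2(\Z^d)$. Let $\cL$ be its generator.

\begin{prop}\label{prop:criterion}
Let $\varphi\geq0$ be finitely supported on $\Z^d$, and let $\sX:=\int_0^TU_t^*\varphi(D)U_t\dd t$. Then
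\begin{equation}\label{eq:FK}
\EE\Tr(e^{\sX}-I)\leq T\|\varphi\|_{\ell^1}+\int_0^T(T-t)\big\langle e^{t(\cL+\varphi)}\varphi,\varphi\big\rangle\dd t.
\end{equation}
Suppose in addition that
\begin{equation}\label{eq:hardyabstract}
\sum_\xi\varphi(\xi)g(\xi)^2\leq\liminf_{t\to0}\frac1{2t}\sum_{\xi,\eta}p_t(\xi,\eta)\big(g(\xi)-g(\eta)\big)^2\qquad\text{for all real }g\in\ell^2.
\end{equation}
Then $\EE\exp\|\sX\|_{\mathrm{op}}\leq1+T\|\varphi\|_{\ell^1}+T^2\|\varphi\|_{\ell^2}^2$.
\end{prop}

\begin{proof}
\emph{Step 1: a supermartingale.} Fix $m\geq1$ and let $h:=T/m$, $V_j:=U_{jh}$. Define
\[
\sH_j:=h\sum_{i<j}V_i^*\varphi(D)V_i,\qquad u_m:=1,\qquad u_j:=e^{h\varphi}P_hu_{j+1}\quad(0\leq j<m).
\]
Each $u_j-1$ is nonnegative and summable. Hence
\[
Z_j:=\Tr\Big(\exp\big(\sH_j+V_j^*(\log u_j)(D)V_j\big)-I\Big)
\]
is well defined. Write $V_{j+1}=U'V_j$, where $U'$ is independent of $V_0,\dots,V_j$ and has the law of $U_h$. By unitarity,
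\[
Z_{j+1}=\Tr\Big(\exp\big(V_j\sH_{j+1}V_j^*+\log(U'^*u_{j+1}(D)U')\big)-I\Big).
\]
The operator $V_j\sH_{j+1}V_j^*$ is a function of $V_0,\dots,V_j$. Average over $U'$, using Lemma \ref{lem:lieb} and \eqref{eq:closure}:
\[
\EE[Z_{j+1}\mid V_0,\dots,V_j]\leq\Tr\Big(\exp\big(\sH_{j+1}+V_j^*(\log P_hu_{j+1})(D)V_j\big)-I\Big)=Z_j.
\]
The last equality holds because $h\varphi+\log P_hu_{j+1}=\log u_j$. Therefore
\begin{equation}\label{eq:discreteFK}
\EE\Tr(e^{\sH_m}-I)=\EE Z_m\leq Z_0=\sum_\xi(u_0(\xi)-1).
\end{equation}

\emph{Step 2: the limit $m\to\infty$.} Put $w_j:=u_j-1$, $\varphi_h:=e^{h\varphi}-1$ and $M_h:=e^{h\varphi}P_h$. Then $w_j=\varphi_h+M_hw_{j+1}$. Since $P_h$ preserves sums,
\[
\|w_j\|_{\ell^1}=\|\varphi_h\|_{\ell^1}+\|w_{j+1}\|_{\ell^1}+\langle P_hw_{j+1},\varphi_h\rangle.
\]
Summing over $j$ and inserting $w_{j+1}=\sum_{i<m-j-1}M_h^i\varphi_h$, we obtain
\[
Z_0=m\|\varphi_h\|_{\ell^1}+\sum_{i=0}^{m-2}(m-1-i)\langle P_hM_h^i\varphi_h,\varphi_h\rangle.
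\]
By the Lie--Trotter formula \cite[Section III.5]{EN00}, $M_h^{\lfloor t/h\rfloor}\to e^{t(\cL+\varphi)}$ strongly. These powers have norm at most $e^{T\|\varphi\|_{\ell^\infty}}$, and $\varphi_h/h\to\varphi$. So $Z_0$ converges to the right-hand side of \eqref{eq:FK}. On the other hand, $\sH_m\to\sX$ in trace norm, because $t\mapsto U_t^*e_\xi$ is continuous. Fatou's lemma in \eqref{eq:discreteFK} gives \eqref{eq:FK}.

\emph{Step 3.} Since $p_t$ is doubly stochastic, the double sum in \eqref{eq:hardyabstract} equals $2\langle g-P_tg,g\rangle$. Thus \eqref{eq:hardyabstract} implies $\langle(\cL+\varphi)g,g\rangle\leq0$ on the domain of $\cL$, and $e^{t(\cL+\varphi)}$ is a contraction. It remains to use $e^{\|\sX\|_{\mathrm{op}}}-1\leq\Tr(e^\sX-I)$.
\end{proof}

\section{Quenched regularization for Kraichnan noise}\label{sec:reg}

\subsection{A Hardy inequality}
For $N\geq2$, set
\[
\cE_N(g):=\frac12\sum_{|k|\leq N}\sum_\xi\fq(\xi,k)\big(g(\xi+k)-g(\xi)\big)^2.
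\]
The next lemma is a truncated form of the weighted lattice inequality in \cite[Proposition 3.1]{Row25}. We prove it in physical space, with a weighted Poincar\'e inequality of the kind used in \cite{Row24}.

\begin{lem}\label{lem:hardy}
There is $c_1=c_1(d,\alpha,c_0)>0$ such that, for all $N\geq2$ and all real $g\in\ell^2$,
\[
c_1\sum_{|\xi|\leq N}|\xi|^{2-2\alpha}g(\xi)^2\leq\cE_N(g).
\]
\end{lem}

\begin{proof}
Let $\zeta_L(\xi):=\min(1,(2-|\xi|/L)_+)$. For $L\geq N$ and $|k|\leq N$ we have $|\xi|\,|\zeta_L(\xi+k)-\zeta_L(\xi)|\leq3N\one_{|\xi|\geq L-N}$. Hence $\limsup_{L\to\infty}\cE_N(\zeta_Lg)\leq\cE_N(g)$, and we may assume that $g$ is finitely supported.

Put $G:=\sum_\xi g(\xi)e_\xi$. The function $(e_{-k}-1)G$ has Fourier coefficients $g(\xi+k)-g(\xi)$. Since $\hat C(k)k=0$, Parseval's identity gives
\begin{equation}\label{eq:physical}
\cE_N(g)=\int_{\T^d}\nabla\bar G\cdot Q_N\nabla G\dd z,\qquad Q_N(z):=\sum_{|k|\leq N}(1-\cos k\cdot z)\hat C(k).
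\end{equation}

Fix $r\in(0,1]$. Let $\chi$ be a cutoff equal to $1$ for $|z|\leq r$, vanishing for $|z|\geq2r$, with $|\nabla\chi|\lesssim1/r$. Let $m$ be the mean of $G$ on the annulus $\{r<|z|<2r\}$, and let $G_1:=\chi\,(G-m)$. Integrating $\nabla\cdot(z|G_1|^2)$ gives $\|G_1\|\leq\frac2d\||z|\nabla G_1\|$. The annulus is connected because $d\geq2$, so Poincar\'e's inequality applies on it. We get
\[
\|G_1\|^2+r^2\|\nabla(G-G_1)\|^2\lesssim\int\min(|z|,r)^2|\nabla G|^2\dd z.
\]
The left-hand side is at least $\frac12\sum_\xi\min(r|\xi|,1)^2g(\xi)^2$. Multiply by $r^{2\alpha-3}$ and integrate over $r\in[1/(2N),1]$. For $1\leq|\xi|\leq N$, the range $r\in[1/(2|\xi|),1/|\xi|]$ contributes a multiple of $|\xi|^{2-2\alpha}$. Therefore
\[
\sum_{|\xi|\leq N}|\xi|^{2-2\alpha}g(\xi)^2\lesssim\int\min\big(|z|^{2\alpha},N^{2-2\alpha}|z|^2\big)|\nabla G|^2\dd z.
\]
Lemma \ref{lem:Q} and \eqref{eq:physical} complete the proof.
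\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}
For $n<\infty$, set
\[
I^n_{N,s}:=\sup_{\|\theta\|\leq1}\int_s^T\|\Lambda_NS^n_{t,s}\theta\|^2\dd t.
\]

\emph{Step 1.} We claim that
\begin{equation}\label{eq:expmoment}
\EE\exp(c_1I^n_{N,s})\lesssim N^{d+4}.
\end{equation}
By stationarity we may take $s=0$. Assume first that $N\leq n$. The family $U^n$ has the properties listed in Section \ref{sec:criterion}. Let $0<|k|\leq n$ and $\eta=\xi+k$. Variation of constants in the It\^o equation for $U^n_te_\xi$, together with \eqref{eq:qv}, gives
\[
p_t(\xi,\eta)\geq\fq(\xi,k)\int_0^te^{-2(t-r)\eta\cdot A\eta}p_r(\xi,\xi)\dd r.
\]
So $\liminf_{t\to0}p_t(\xi,\xi+k)/t\geq\fq(\xi,k)$. By Fatou's lemma, the right-hand side of \eqref{eq:hardyabstract} is at least $\cE_N(g)$. By Lemma \ref{lem:hardy}, Proposition \ref{prop:criterion} applies with $\varphi(\xi)=c_1|\xi|^{2-2\alpha}\one_{|\xi|\leq N}$ and gives $\EE\exp\|\sX\|_{\mathrm{op}}\lesssim N^{d+4}$. Lemma \ref{lem:basic}(b) and Jensen's inequality give $c_1I^n_{N,0}\leq\EE[\|\sX\|_{\mathrm{op}}\mid W]$. This proves \eqref{eq:expmoment} for $N\leq n$.

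If $|\xi|>n$, then $|\xi|^{2-2\alpha}\leq n^{-2\alpha}|\xi|^2\lesssim\xi\cdot A_n\xi$. For $N>n$, \eqref{eq:energy} therefore shows that $I^n_{N,0}-I^n_{n,0}$ is bounded by a deterministic constant. So \eqref{eq:expmoment} holds for all $N$.

\emph{Step 2.} Let $s_{N,i}:=iT/N^2$ and
\[
\Xi_n:=\sum_{N\geq2}\sum_{i=1}^{N^2}N^{-d-8}\exp\big(c_1I^n_{N,s_{N,i}}\big).
\]
By \eqref{eq:expmoment}, $\sup_n\EE\,\Xi_n<\infty$. By Lemma \ref{lem:basic}(b) and convexity, $(\Xi_n)$ is a submartingale. Doob's inequality gives $\PP(\Xi>\lambda)\lesssim1/\lambda$ for $\Xi:=1+\sup_n\Xi_n$.

Let $s\in[s_{N,i-1},s_{N,i}]$. The interval $[s,s_{N,i}]$ contributes at most $T$ to $I^n_{N,s}$, since $\|\Lambda_N\|_{\mathrm{op}}\leq N$. On the remaining interval we use \eqref{eq:energy}. Thus, for all $s$, $N$ and $n<\infty$,
\[
I^n_{N,s}\leq T+I^n_{N,s_{N,i}}\leq T+c_1^{-1}\big((d+8)\log N+\log\Xi\big).
\]
Since $\Lambda_N$ has finite rank, this bound passes to $n=\infty$ by Lemma \ref{lem:limit}. The adjoint estimate follows from Lemma \ref{lem:basic}(c). \qed

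\medskip
Summing \eqref{eq:quenched} over dyadic $N$ gives, for $\beta<1-\alpha$, the bound $(1+K)\|\theta\|^2$ for the squared $L^2_tH^\beta_x$ norms, up to a constant. Interpolate between $L^2_x$ and $H^{\beta'}_x$, with $\beta<\beta'<1-\alpha$, and put $\eps:=1-\beta/\beta'>0$. We obtain, for all $s\leq t$ and $n\leq\infty$,
\begin{equation}\label{eq:smoothing}
\int_s^t\Big(\|S^n_{r,s}\theta\|_{H^\beta_x}^2+\|(S^n_{t,r})^*\theta\|_{H^\beta_x}^2\Big)\dd r\lesssim(1+K)(t-s)^\eps\|\theta\|^2.
\end{equation}

\subsection{The flow property at all times}

\begin{prop}\label{prop:flow}
Let $\alpha<1/2$. Almost surely, $S_{t,s}=S_{t,r}S_{r,s}$ for all $0\leq s\leq r\leq t\leq T$.
\end{prop}

\begin{proof}
Fix $\beta\in(1/2,1-\alpha)$. By \eqref{eq:ito}, $\EE[S_{u,0}e_\xi]=e^{-u\,\xi\cdot A\xi}e_\xi$. Condition $S_{t+u,0}e_\xi=S_{t+u,u}S_{u,0}e_\xi$ on the increments after time $u$. Jensen's inequality gives
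\[
\EE\|S_{t,0}e_\xi\|_{H^\beta_x}^2\leq e^{2u\,\xi\cdot A\xi}\,\EE\|S_{t+u,0}e_\xi\|_{H^\beta_x}^2.
\]
Average over $u\in[0,T]$ and apply \eqref{eq:smoothing} on $[0,2T]$. We find $\sup_{t\leq T}\EE\|S_{t,0}e_\xi\|_{H^\beta_x}^2<\infty$. The same holds for the adjoints.

Fix $s<t$ and $\xi,\eta$, and consider the continuous process
\[
\Delta_N(r):=\langle S_{t,s}e_\xi,e_\eta\rangle-\langle\Pi_NS_{r,s}e_\xi,\Pi_NS_{t,r}^*e_\eta\rangle,\qquad r\in[s,t].
\]
For fixed $r$, Lemma \ref{lem:limit} shows that $\Delta_N(r)=\langle(I-\Pi_N)S_{r,s}e_\xi,(I-\Pi_N)S_{t,r}^*e_\eta\rangle$ almost surely. The two factors are independent, so $\EE|\Delta_N(r)|^2\lesssim_{\xi,\eta}N^{-4\beta}$.

Choose $\ell\in(2,4\beta)$ and $\vartheta\in(1/\ell,1/2)$. On a grid of mesh $N^{-\ell}$, the maximum of $|\Delta_N|$ tends to zero in $L^2_\omega$. By \eqref{eq:holder} and Kolmogorov's criterion, the $C^\vartheta$ seminorm of $\Delta_N$ has mean $\lesssim N$. So the largest oscillation between grid points has mean $\lesssim N^{1-\ell\vartheta}\to0$. Hence $\sup_r|\Delta_N(r)|\to0$ in probability.

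It follows that, almost surely, $\langle S_{t,s}e_\xi,e_\eta\rangle=\langle S_{r,s}e_\xi,S_{t,r}^*e_\eta\rangle$ for all $\xi,\eta$, all rational $s<t$ and all $r\in[s,t]$. Both sides are separately continuous in $s$ and in $t$, which removes the restriction to rational times.
\end{proof}

From now on $\alpha<1/2$. We let $\Omega_0$ be the event on which \eqref{eq:transformed} is uniformly parabolic for every $n$, and on which Theorem \ref{thm:reg}, Proposition \ref{prop:flow} and the convergence in Lemma \ref{lem:limit} hold. Apart from the statements about It\^o solutions, all remaining arguments are deterministic, at a fixed $\omega\in\Omega_0$.

\section{Existence and uniqueness results}\label{sec:wp}

We write the proofs for initial time $0$. They apply with the same constants to any initial time, because \eqref{eq:smoothing} is uniform in $s$.

\subsection{The Duhamel operator}
Let $Y^\beta:=L^1_TL^2_x+L^2_TH^{-\beta}_x$. Define $\cG=\cG^\infty$ by \eqref{eq:duhamel}. The next proof uses the dyadic decomposition of a triangle, as in Christ and Kiselev \cite{CK01}.

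\begin{lem}\label{lem:duhamel}
Let $0<\beta<1-\alpha$, $\theta_0\in L^2_x$, $F\in Y^\beta$ and $y^n_t:=S^n_{t,0}\theta_0+\cG^nF(t)$. Then, for $2\leq n\leq\infty$,
\[
\|y^n\|_{X^\beta}\lesssim(1+K)\big(\|\theta_0\|+\|F\|_{Y^\beta}\big).
\]
Moreover, $y^n\to y^\infty$ in $L^2_TH^\beta_x$, and weakly in $L^2_x$ uniformly in time. For adapted data, $y^\infty$ is the It\^o solution at level $\infty$.
\end{lem}

\begin{proof}
The bounds for $S^n_{t,0}\theta_0$ and for $\sup_t\|\cG^nF(t)\|$ follow from \eqref{eq:smoothing} and duality. For $F\in L^1_TL^2_x$, the $L^2_TH^\beta_x$ bound follows from Minkowski's inequality.

Now let $F,\psi\in L^2_TL^2_x$. Up to a null set, the triangle $\{r<t\}$ is the disjoint union of the squares $I^-\times I^+$. Here $I$ runs over the dyadic subintervals of $[0,T]$, and $I^\pm$ are its two halves. Let $m_I$ be the midpoint of $I$. By the flow property,
\[
\int_0^T\langle\cG^nF(t),\psi_t\rangle\dd t=\sum_I\Big\langle\int_{I^-}S^n_{m_I,r}F_r\dd r,\ \int_{I^+}(S^n_{t,m_I})^*\psi_t\dd t\Big\rangle.
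\]
By the dual form of \eqref{eq:smoothing}, the term indexed by $I$ is at most a constant times
\[
(1+K)|I|^\eps\,\|F\|_{L^2(I;H^{-\beta}_x)}\|\psi\|_{L^2(I;H^{-\beta}_x)}.
\]
Apply the Cauchy--Schwarz inequality in each generation, and sum the geometric series. By duality and density, $\|\cG^nF\|_{L^2_TH^\beta_x}\lesssim(1+K)\|F\|_{L^2_TH^{-\beta}_x}$.

Suppose that $\theta_0$ and $F$ have finitely many Fourier modes, bounded in time. Then Lemma \ref{lem:limit} shows that each Fourier coefficient of $y^n$ is continuous and converges uniformly. Such data are dense, so the same holds in general. The sequence $y^n$ is also bounded in $X^{\beta'}$ for $\beta<\beta'<1-\alpha$, because $Y^\beta\subset Y^{\beta'}$. This gives convergence in $L^2_TH^\beta_x$.

For adapted data, $y^n$ solves \eqref{eq:ito} by Lemma \ref{lem:basic}(a). Since $y^n\to y^\infty$ in $L^2_TL^2_x$ almost surely and $\sum_j\|\sigma_j\|_{L^\infty_x}^2<\infty$, the stochastic integrals converge in probability.
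\end{proof}

\subsection{Subcritical perturbations}

\begin{definition}\label{def:sub}
A family of operators $B=(B_t)$ is \emph{subcritical} if it is a finite sum of strongly measurable families $B^i_t:H^{\mu_i}_x\to H^{-\nu_i}_x$, whose norms belong to $L^{q_i}(0,T)$, with
\[
\mu_i,\nu_i\in(0,1-\alpha),\qquad \frac{\mu_i+\nu_i}{2-2\alpha}+\frac1{q_i}<1.
\]
The \emph{size} of $B$ is the sum of these $L^{q_i}$ norms.
\end{definition}

Given the exponents, we take $\beta<1-\alpha$ so close to $1-\alpha$ that $\mu_i,\nu_i<\beta$ and
\[
\delta_i:=1-\frac1{q_i}-\frac{\mu_i+\nu_i}{2\beta}>0.
\]

\begin{lem}\label{lem:volterra}
Fix the exponents and $M>0$. There is an equivalent norm $\|\cdot\|_*$ on $X^\beta$, with constants depending only on $K$, $M$ and the exponents, such that
\begin{equation}\label{eq:contraction}
\|\cG^nB\theta\|_*\leq\tfrac14\|\theta\|_*
\end{equation}
for all $n\leq\infty$ and all subcritical $B$ of size at most $M$.

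Moreover, let $B_n$ be such families, and let $r^n$ be bounded in $X^\beta$ and tend to zero in $L^2_TH^\beta_x$. If $\rho^n\in X^\beta$ solves $\rho^n=r^n-\cG^nB_n\rho^n$, then $\rho^n-r^n\to0$ in $X^\beta$.
\end{lem}

\begin{proof}
Let $0<\nu<\beta$ and $\varrho:=2\beta/(2\beta-\nu)$. We first show that
\begin{equation}\label{eq:split}
\|F\|_{Y^\beta}\leq2\|F\|_{L^\varrho_TH^{-\nu}_x}.
\end{equation}
Put $h_t:=\|F_t\|_{H^{-\nu}_x}$ and normalize $\int h_t^\varrho\dd t=1$. Split $F_t$ at $\langle\xi\rangle=h_t^{\varrho/(2\beta)}$. The low part has $L^2_x$ norm at most $h_t^\varrho$. The high part has squared $H^{-\beta}_x$ norm at most $h_t^\varrho$. This proves \eqref{eq:split}.

By \eqref{eq:split}, H\"older's inequality in time and interpolation in space, for every interval $I$,
\begin{equation}\label{eq:local}
\|\one_IB\theta\|_{Y^\beta}\leq2M\max_i\Big[|I|^{\delta_i}\big(\sup_{t\in I}\|\theta_t\|\big)^{1-\mu_i/\beta}\|\theta\|_{L^2(I;H^\beta_x)}^{\mu_i/\beta}\Big].
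\end{equation}
By Lemma \ref{lem:duhamel}, we can divide $[0,T]$ into consecutive intervals $I_1,\dots,I_m$ so short that $\|\cG^n(\one_{I_i}B\theta)\|_{X^\beta}\leq\frac18\|\theta\|_{X^\beta(I_i)}$. Define $\|\theta\|_*:=\sum_i2^{-i}\|\theta\|_{X^\beta(I_i)}$. Since $\cG^n(\one_{I_i}B\theta)$ vanishes before $I_i$,
\[
\|\cG^nB\theta\|_*\leq\frac18\sum_j2^{-j}\sum_{i\leq j}\|\theta\|_{X^\beta(I_i)}\leq\frac14\|\theta\|_*.
\]
For the last claim, write $\rho^n-r^n=-(I+\cG^nB_n)^{-1}\cG^nB_nr^n$. The inverse is uniformly bounded by \eqref{eq:contraction}, and $B_nr^n\to0$ in $Y^\beta$ by \eqref{eq:local}.
\end{proof}

\subsection{The linear equation}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
We check that $B_t:=b_t\cdot\nabla$ is subcritical, with size $\lesssim\|b\|_{\mathcal D}$.

In case (H), take $\nu\in(\alpha,\gamma\wedge\frac12)$ and $\mu:=1-\nu$. Multiplication by a $C^\gamma_x$ function is bounded on $H^{-\nu}_x$. Hence $B_t:H^\mu_x\to H^{-\nu}_x$ with norm $\lesssim\|b_t\|_{C^\gamma_x}$.

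In case (D), H\"older's and Sobolev's inequalities give $B_t:H^1_x\to H^{-d/p}_x$ with norm $\lesssim\|b_t\|_{L^p_x}$. Since $B_t\theta=\nabla\cdot(b_t\theta)$, we also have $B_t:H^{d/p}_x\to H^{-1}_x$. By interpolation,
\begin{equation}\label{eq:divfree}
\|b_t\cdot\nabla\theta\|_{H^{-\mu}_x}\lesssim\|b_t\|_{L^p_x}\|\theta\|_{H^\mu_x},\qquad \mu=\nu:=\frac12+\frac d{2p}.
\end{equation}
In both cases, the inequality in Definition \ref{def:sub} is the one in Assumption \ref{ass:drift}.

Equation \eqref{eq:mild} reads $(I+\cG^nB)\theta^n=S^n_{\cdot,0}\theta_0+\cG^nf$. By \eqref{eq:contraction}, it has a unique solution in $X^\beta$ for every $\beta$ close to $1-\alpha$, given by a Neumann series and bounded uniformly in $n$. This proves (i).

For (ii), the difference $\theta^n-\tilde\theta^n$ solves the equation with drift $b$, datum $\theta_0-\tilde\theta_0$ and forcing $f-\tilde f-(b-\tilde b)\cdot\nabla\tilde\theta^n$. The last term is estimated in $Y^\beta$ by \eqref{eq:local}.

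For (iii), $\rho^n:=\theta^n-\theta$ satisfies $\rho^n=r^n-\cG^nB\rho^n$, where
\begin{equation}\label{eq:rn}
r^n:=(S^n_{\cdot,0}-S_{\cdot,0})\theta_0+(\cG^n-\cG)(f-b\cdot\nabla\theta).
\end{equation}
Lemmas \ref{lem:duhamel} and \ref{lem:volterra} give the convergence.

Finally, let the data be adapted. Every term of the Neumann series is progressively measurable, hence so is $\theta$. By Lemma \ref{lem:duhamel}, $\theta$ is an It\^o solution. Conversely, let $\bar\theta$ be an It\^o solution with paths in $\cX$. Then $F:=f-b\cdot\nabla\bar\theta$ is progressively measurable with paths in $Y^\beta$. Lemmas \ref{lem:itouniq} and \ref{lem:duhamel} give $\bar\theta=S_{\cdot,0}\theta_0+\cG F$. So $\bar\theta$ is a mild solution, and $\bar\theta=\theta$.
\end{proof}

We record two further properties. First, insert $(S^n_{t,u})^*=(S^n_{r,u})^*(S^n_{t,r})^*$, for $u\leq r\leq t$, in \eqref{eq:mild}. This shows that the restriction of a mild solution to $[r,T]$ is the mild solution with datum $\theta^n_r$.

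Second, let $b$ be of type (D) and $n<\infty$. Since $Y^\beta\subset L^1_TL^2_x+L^2_TH^{-1}_x$, the mild solution is variational. In the variables of \eqref{eq:transformed} the drift is still divergence-free, so it drops out of the chain rule for variational solutions. Thus, if $y=(y^1,\dots,y^m)$ is a vector of unforced solutions and $\Upsilon$ is $C^2$, with bounded Hessian on a convex set containing the range of $y$, then
\begin{equation}\label{eq:chain}
\int\Upsilon(y_t)\dd x+\sum_{i,j}\int_0^t\!\!\int\partial_{ij}\Upsilon(y)\,\nabla y^i\cdot A_n\nabla y^j\dd x\dd r=\int\Upsilon(y_0)\dd x.
\end{equation}
The usual energy and truncation arguments also give
\begin{equation}\label{eq:apriori}
\sup_t\|\theta^n_t\|_E\leq\|\theta_0\|_E+\|f\|_{L^1_TE},\qquad E\in\{L^2_x,L^\infty_x\}.
\end{equation}
By Theorem \ref{thm:wp}(iii), \eqref{eq:apriori} holds for $n=\infty$ as well.

\subsection{Application to active scalars}

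\begin{lem}\label{lem:nonlinear}
Let Assumption \ref{ass:active} hold. There is $\beta_0<1-\alpha$ such that, for $\theta\in X^{\beta_0}\cap L^\infty_TE$, the family $\widetilde B^\theta_t\rho:=\nabla\cdot(\theta_t\,\sR\rho)$ is subcritical. Its exponents are fixed, and its size is bounded in terms of the norm of $\theta$.
\end{lem}

\begin{proof}
In case (BS), fix $\beta_0\in(1/2,1-\alpha)$ and $\mu\in(0,1/2)$. We have $\|\sR\rho\|_{L^\infty_x}\lesssim\|\rho\|_{H^\mu_x}$. By \eqref{eq:divfree} with $p=\infty$,
\[
\|\widetilde B^\theta_t\rho\|_{H^{-1/2}_x}\lesssim\|\theta_t\|_{H^{1/2}_x}\|\rho\|_{H^\mu_x}.
\]
By interpolation, $\theta\in L^{4\beta_0}_TH^{1/2}_x$. So we may take $\nu=1/2$ and $q=4\beta_0$, and both terms in the condition of Definition \ref{def:sub} are smaller than $1/2$.

In case (CZ), the bound $\alpha<1-1/\sqrt2$ allows us to choose $\mu\in\big(\frac\alpha{1-\alpha},\frac{1-\alpha}{2-\alpha}\big)$. Then choose $\beta_0<1-\alpha$ and $\varsigma$ with $\alpha<\varsigma<\mu\beta_0$. For $|h|\leq1$, the embedding $H^\mu_x\subset L^{2/(1-\mu)}_x$ gives
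\begin{align*}
\|\delta_h(\theta v)\|&\leq\|\theta\|_{L^\infty_x}\|\delta_hv\|+\|\delta_h\theta\|_{L^{2/\mu}_x}\|v\|_{L^{2/(1-\mu)}_x}\\
&\lesssim|h|^{\mu\beta_0}\Big(\|\theta\|_{L^\infty_x}+\|\theta\|_{L^\infty_x}^{1-\mu}\|\theta\|_{H^{\beta_0}_x}^\mu\Big)\|v\|_{H^\mu_x}.
\end{align*}
So $\|\theta v\|_{H^\varsigma_x}$ obeys the same bound without the factor $|h|^{\mu\beta_0}$. Take $v=\sR\rho$, $\nu=1-\varsigma$ and $q=2/\mu$. Then
\[
\frac{\mu+\nu}{2-2\alpha}+\frac1q<\frac12+\frac\mu2\cdot\frac{2-\alpha}{1-\alpha}<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:active}]
Let $M\geq\|\theta_0\|_E+\|f\|_{L^1_TE}$, and fix $p<\infty$ with $2/p<1-2\alpha$. If $\sup_t\|\vartheta_t\|_E\leq M$, then $\sR\vartheta$ is of type (D), with $\|\sR\vartheta\|_{L^\infty_TL^p_x}\lesssim M$. Let $\mathcal T^n\vartheta$ be the solution of the linear equation with this drift. Take $\beta\geq\beta_0$ close to $1-\alpha$. By Theorem \ref{thm:wp} and \eqref{eq:apriori}, there is $R=R(K,M)$ such that $\mathcal T^n\vartheta$ lies in the closed set
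\[
\mathcal B:=\Big\{\theta\in X^\beta:\ \sup_t\|\theta_t\|_E\leq M,\ \|\theta\|_{X^\beta}\leq R\Big\}.
\]
For $\vartheta,\vartheta'\in\mathcal B$, put $\theta=\mathcal T^n\vartheta$ and $\theta'=\mathcal T^n\vartheta'$. Then
\[
\theta-\theta'=-\cG^n\big(\sR\vartheta\cdot\nabla(\theta-\theta')\big)-\cG^n\widetilde B^{\theta'}(\vartheta-\vartheta').
\]
By Lemmas \ref{lem:volterra} and \ref{lem:nonlinear}, there is one norm $\|\cdot\|_*$ for which $\|\theta-\theta'\|_*\leq\frac13\|\vartheta-\vartheta'\|_*$. So $\mathcal T^n$ has a unique fixed point in $\mathcal B$. Every mild solution in $\cX\cap L^\infty_TE$ solves the linear equation with its own drift, so it lies in $\mathcal B$ and equals this fixed point.

For two solutions $\theta,\theta'$ with different data, the difference solves a linear equation with the subcritical family $\sR\theta\cdot\nabla+\widetilde B^{\theta'}$. This gives the Lipschitz bound. Likewise, $\rho^n:=\theta^n-\theta$ solves
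\[
\rho^n=r^n-\cG^n\big(\sR\theta^n\cdot\nabla+\widetilde B^\theta\big)\rho^n,
\]
with $r^n$ as in \eqref{eq:rn} for $b=\sR\theta$. Lemma \ref{lem:volterra} gives convergence. The flow property follows from restriction to $[r,T]$ and uniqueness. The last claim is Theorem \ref{thm:diss}, proved below, applied to the drift $\sR\theta^n$.
\end{proof}

\section{Anomalous dissipation for all drifts}\label{sec:diss}

If $\theta$ dissipates little, then $e^{i\lambda\theta}$ is close to a solution, and so is nearly bounded in $L^2_TH^\beta_x$, for a large range of $\lambda$. For $\beta>1/2$ this forces $\theta$ to be almost constant. The last step plays the role of De Giorgi's lemma that a sufficiently regular function cannot jump.

\begin{proof}[Proof of Theorem \ref{thm:diss}]
Restart the equation at time $s$. The energy is non-increasing, so we may take $s=0$ and $t=\tau$. By Theorem \ref{thm:wp}(iii) and weak lower semicontinuity, it suffices to treat $n<\infty$, with $c$ independent of $n$. Write $\theta=\theta^n$, normalize $\|\theta_0\|=1$, and put
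\[
D:=1-\|\theta_\tau\|^2=2\int_0^\tau\|A_n^{1/2}\nabla\theta_r\|^2\dd r.
\]
We may assume $D\leq1/2$. Fix $\beta\in(1/2,1-\alpha)$. Let $R=R(K,M)$ bound the $X^\beta$ norm of every unforced solution whose datum has norm at most one.

\emph{Step 1.} For $\lambda>0$, let $y$ be the complex solution with datum $e^{i\lambda\theta_0}$. By the maximum principle, $|y|\leq1$. Apply \eqref{eq:chain} to $\Upsilon(\theta,y)=\frac12|e^{i\lambda\theta}-y|^2$. On $\{|y|\leq1\}$, its Hessian evaluated on a vector $(\theta',y')$ is at least $-2\lambda^2\theta'^2$. Hence $\|e^{i\lambda\theta_r}-y_r\|^2\leq2\lambda^2D$ for $r\leq\tau$, and
\[
\int_0^\tau\|\delta_he^{i\lambda\theta_r}\|^2\dd r\lesssim R^2|h|^{2\beta}+\lambda^2D.
\]
We have $|\delta_he^{i\lambda\theta}|^2=2-2\cos(\lambda\delta_h\theta)$. Averaging over $\lambda\in[0,m]$, for an integer $m\geq1$, gives
\begin{equation}\label{eq:avg}
\int_0^\tau\!\!\int\min(m|\delta_h\theta_r|,1)^2\dd x\dd r\lesssim R^2|h|^{2\beta}+m^2D.
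\end{equation}

\emph{Step 2.} Let $z\in[-\pi,\pi]^d$ and $h=z/m$. At each $x$, one of the increments $\delta_h\theta(x+jh)$, $0\leq j<m$, has modulus at least $|\delta_z\theta(x)|/m$. Summing \eqref{eq:avg} over these $m$ translates, we obtain
\begin{equation}\label{eq:Jupper}
J:=\int_0^\tau\!\!\iint\min(|\delta_z\theta_r(x)|,1)^2\dd x\dd z\dd r\lesssim R^2m^{1-2\beta}+m^3D.
\end{equation}

\emph{Step 3.} The mean of $\theta$ stays zero, so $\iint|\delta_z\theta_r|^2\dd x\dd z=2\|\theta_r\|^2\geq1$ for $r\leq\tau$. By interpolation and Sobolev's inequality, $X^\beta$ embeds in $L^\ell_{T}L^\ell_x$ with $\ell:=2+4\beta/d$. For $L\geq1$, split the integral according to whether $|\delta_z\theta|\leq L$:
\[
\tau\leq L^2J+C'R^\ell L^{2-\ell},
\]
where $C'$ is a constant. Choose $L$ so that the last term is at most $\tau/2$. Then $J\geq\tau/(2L^2)$. Since $\beta>1/2$, we can next choose $m$ so large that the first term in \eqref{eq:Jupper} accounts for at most half of this lower bound. It follows that $D\geq c(R,\tau)>0$.
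\end{proof}

\appendix
\section{Technical lemmas}\label{app}

\subsection{Lieb's theorem for trace class operators}
Lieb's theorem \cite[Theorem 6]{Lie73} states that, for a Hermitian matrix $\sH$, the map $\sA\mapsto\Tr\exp(\sH+\log\sA)$ is concave on positive definite matrices.

\begin{lem}\label{lem:lieb}
Let $\sH\geq0$ be a deterministic trace class operator on a separable Hilbert space. Let $\sA\geq0$ be a random trace class operator with $\EE\Tr\sA<\infty$. Then
\[
\EE\Tr\big(e^{\sH+\log(I+\sA)}-I\big)\leq\Tr\big(e^{\sH+\log(I+\EE\sA)}-I\big).
\]
\end{lem}

\begin{proof}
Let $\pi_m$ be finite-rank projections increasing to $I$. For $\pi_m\sH\pi_m$ and $\pi_m\sA\pi_m$, the inequality follows from Lieb's theorem and Jensen's inequality. These compressions converge in the trace norm $\|\cdot\|_1$. The identity
\[
\log(I+\sA)-\log(I+\sA')=\int_1^\infty(u+\sA)^{-1}(\sA-\sA')(u+\sA')^{-1}\dd u
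\]
gives $\|\log(I+\sA)-\log(I+\sA')\|_1\leq\|\sA-\sA'\|_1$ for $\sA,\sA'\geq0$. The map $\sX\mapsto e^\sX-I$ is also continuous in trace norm. So the traces on both sides converge, and Fatou's lemma gives the claim.
\end{proof}

\subsection{A lower bound for the truncated covariance}

\begin{lem}\label{lem:Q}
There is $c=c(d,\alpha,c_0)>0$ such that the matrix $Q_N$ in \eqref{eq:physical} satisfies
\[
Q_N(z)\geq c\min\big(|z|^{2\alpha},N^{2-2\alpha}|z|^2\big)I\qquad\forall N\geq2,\ z\in[-\pi,\pi]^d.
\]
\end{lem}

\begin{proof}
We may assume equality in \eqref{eq:lower}, and that $N$ is an integer. Let $|v|=1$ and $z\neq0$. Choose $i$ with $z_i\neq0$, and $j\neq i$. Let $k_i,k_j$ be the corresponding coordinate vectors. At least two of $k_i$, $k_j$, $k_i+k_j$ satisfy $k\cdot z\notin2\pi\Z$, and at most one of them is parallel to $v$. So there is $k$ with
\begin{equation}\label{eq:goodk}
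|k|\leq2,\qquad k\cdot z\notin2\pi\Z,\qquad P_k^\perp v\neq0.
\end{equation}
Hence $Q_N(z)\geq Q_2(z)>0$. By compactness, this proves the claim for $|z|\geq1/2$.

For $m\geq2$ and unit vectors $u,v$, consider
\[
m^{-d-2}\sum_{0<|k|\leq m}(k\cdot u)^2|P_k^\perp v|^2.
\]
This function is continuous in $(u,v)$, and it is positive by \eqref{eq:goodk}. As $m\to\infty$ it converges uniformly to $\int_{|k|\leq1}(k\cdot u)^2|P_k^\perp v|^2\dd k>0$. It is therefore bounded below, uniformly in $m,u,v$.

Now let $|z|<1/2$ and $m:=\min(N,\lfloor1/|z|\rfloor)\geq2$. For $|k|\leq m$ we have $1-\cos k\cdot z\geq(k\cdot z)^2/4$. Consequently
\[
v\cdot Q_N(z)v\gtrsim m^{-d-2\alpha}\sum_{0<|k|\leq m}(k\cdot z)^2|P_k^\perp v|^2\gtrsim m^{2-2\alpha}|z|^2.
\]
Since $m\geq\frac12\min(N,1/|z|)$, the claim follows.
\end{proof}

\end{document}
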